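\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{\bf Counting Algebraic Integers of Large Degree\\ with Ensembles of Real Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a real interval, or a disc with real center, of capacity greater than $1$. We find the asymptotic number of monic integer polynomials of degree $N$ with all roots in $K$, as $N\to\infty$ with $K$ fixed. It is the partition function of the Pfaffian point process with weight $\mathbf 1_K$, multiplied by an explicit theta series on a lattice of infinite rank. This counts the algebraic integers of large degree and bounded house, and the isogeny classes of abelian varieties of large dimension over a fixed prime field. For intervals we also show that the conjugates of a typical algebraic integer have the spacing statistics of the Pfaffian process.
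\end{abstract}

\noindent The Pfaffian point processes of Borodin and Sinclair \cite{BS} describe the roots of random real polynomials as well as the eigenvalues of real matrices. The interest in polynomials is arithmetic. A partition function is then the volume of a set of real polynomials, and that volume should count the integer polynomials in the set. The geometry of numbers justifies this when the degree is fixed and the set is dilated \cite{CV,GG,AP,CH,DH}. The asymptotics of random matrix theory, on the other hand, concern large degree. It is natural to ask whether these ensembles still describe integer polynomials when the degree grows and nothing else does.

We consider the classical form of this question, in which the roots are confined to a compact set $K$. By theorems of Fekete, Fekete and Szeg\H o, and Robinson \cite{Fe,FS,Ro}, an interval or a disc with real center contains finitely many complete sets of conjugate algebraic integers if its capacity $c$ is less than $1$, and infinitely many if $c>1$. Smith \cite{Sm} determined their possible limiting distributions, and Orloski and Talebizadeh Sardari \cite{OS} counted them on the logarithmic scale. The most studied case is that of Weil polynomials over $\F_q$. There DiPippo and Howe \cite{DH} found the asymptotics for fixed dimension $g$ as $q\to\infty$. For fixed $q$, their lower bound and the upper bound of Lipnowski and Tsimerman \cite{LT} determine the count up to a factor $e^{O(g\log g)}$. We know of no earlier asymptotic formula in the degree for any fixed set of capacity greater than $1$.

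Here we prove such a formula for all these intervals and discs. The volume gives the right order of magnitude, but in general not the right constant. The trace of a typical real polynomial with roots in $K$ has bounded variance, as do its other low power sums, so their integrality is felt for every $N$. The correction is a theta series. For Weil polynomials it differs from $1$ by less than $10^{-33}$.

The proof treats the coefficients in three groups. The last $N-N^{0.6}$ can be rounded without disturbing the roots. Those with index between $\log^2N$ and $N^{0.6}$ are adjusted one at a time by a flow on the roots. The first $\log^2N$ are handled by Poisson summation, which turns the count into a sum of ensemble averages. Several tools are borrowed: the energy method for equidistribution (see \cite{FRL}), the operator $\cos(\sigma\,d/dz)$ studied by de Bruijn \cite{dB}, and Johansson's changes of variables for linear statistics \cite{J1,J2}. We do not treat other compact sets, and our result on spacings is for intervals only.

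\section{The Point Process Associated to a Compact Set}

Fix $z_0\in\R$ and $c>1$. Throughout, $K$ is one of the following two sets of capacity $c$:
\begin{align*}
&\text{the interval }[z_0-2c,\,z_0+2c], &&\psi(\theta)=z_0+2c\cos\theta, &&\beta=1;\\
&\text{the disc }\{|z-z_0|\le c\}, &&\psi(\theta)=z_0+ce^{i\theta}, &&\beta=2.
\end{align*}
Let $\cP_N(K)$ be the set of real polynomials
\[
f(z)=z^N+a_1z^{N-1}+\dots+a_N=\prod_{j=1}^N(z-\alpha_j)
\]
with all roots in $K$. We regard it as a subset of $\R^N$, and we let $\cZ_N(K)$ be its set of integer points. For a function $Q$ we write $\Tr_fQ=\sum_jQ(\alpha_j)$.

Take as coordinates the real roots of $f$ and its $M$ roots in the upper half plane. In these coordinates Lebesgue measure has density $2^M|\Delta|$, where $\Delta=\prod_{i<j}(\alpha_j-\alpha_i)$. Thus the roots of a uniformly chosen element of $\cP_N(K)$ form the point process of \cite{BS} with weight function $\mathbf 1_K$. We write $\E$ for averages over this process. Its partition function is the volume of $\cP_N(K)$, which is known \cite{DH,Fam}:
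\begin{equation}\label{eq:Z}
Z_N(K)=c^{N(N+1)/2}\prod_{j=0}^{N-1}b_j,\qquad
b_j=\begin{cases}2\int_{-1}^1(1-x^2)^j\,dx&\text{(interval)},\\[2pt]
\int_{-1}^1(1-x^2)^{\lfloor j/2\rfloor}\,dx&\text{(disc)}.\end{cases}
\end{equation}
Note that $b_j\asymp(j+1)^{-1/2}$.

\section{A Theta Series Associated to $K$}

The equilibrium measure $\mu$ of $K$ is the image of $d\theta/2\pi$ under $\psi$. Put $F_0=1$, and for $k\ge1$ define the real polynomial $F_k$ by $F_k(\psi(\theta))=2\cos k\theta$ for the interval and $F_k(\psi(\theta))=e^{ik\theta}$ for the disc. Then $c^kF_k$ is monic of degree $k$, and the $F_k$ are orthogonal in $L^2(\mu)$ with norms at least $1$. For a real polynomial $Q=\sum Q_kF_k$ we set $\|Q\|^2=\sum_{k\ge1}Q_k^2$ and, with $e(t)=e^{2\pi it}$,
\[
\gamma_N(Q)=e\big(NQ_0+\mathfrak m(Q)\big)\exp\Big(-\frac{4\pi^2}{\beta}\sum_{k\ge1}kQ_k^2\Big).
\]
Here $\mathfrak m(Q)=-\sum_{k\ge1}Q_{2k}$ for the interval and $\mathfrak m(Q)=0$ for the disc.

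The arithmetic enters through the necklace polynomials $M_k$, of degree $k$, defined by $z^k=\sum_{d\mid k}dM_d(z)$; see \cite{MR}. Put $X_k(f)=\Tr_fM_k$ and $X^{(k)}=(X_1,\dots,X_k)$. Taking logarithms shows that
\[
1+a_1t+\dots+a_Nt^N\equiv\prod_{k=1}^N(1-t^k)^{X_k}\pmod{t^{N+1}}.
\]
Hence $X_k+a_k$ is a polynomial in $a_1,\dots,a_{k-1}$, and $X^{(k)}\in\Z^k$ exactly when $a_1,\dots,a_k$ are integers. In particular $X^{(N)}$ is a volume preserving system of coordinates.

Let $\cL$ be the set of finite integer combinations of the $M_k$. For a real polynomial $R$ with $R(0)=0$ we define
\[
\Theta_N(R)=\sum_{Q\in\cL}\gamma_N(Q+R),\qquad \Theta_N=\Theta_N(0).
\]
Since $M_k=(c^k/k)F_k+\text{lower terms}$, the elements $Q\in\cL+R$ with $\|Q\|\le A$ satisfy
\begin{equation}\label{eq:count}
\deg Q\le C\log(2+A),\qquad\text{and number at most }\exp\big(C\log^2(2+A)\big).
\end{equation}
(For the second claim, choose the integer coordinates of $Q$ from the top down.) So the series converges absolutely, and uniformly in $N$.

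\begin{lemma}\label{lem:theta}
Let $v_k=2c^{2k}/(\beta k)$ and $\vartheta_k(x)=\sum_{a\in\Z}e^{-2\pi^2v_ka^2}e(ax)$. Then for all $N$,
\[
0<\prod_{k\ge1}\min\vartheta_k\le\Theta_N\le\prod_{k\ge1}\max\vartheta_k<\infty .
\]
\end{lemma}

\begin{proof}
The function $t\mapsto\gamma_N(\sum_{k\le m}t_kM_k)$ is the Fourier transform of a Gaussian density $g_m$ on $\R^m$. Under $g_m$, the $k$th coordinate has variance $v_k$ given the earlier ones. For $R=\sum_{k\le m}s_kM_k$, Poisson summation gives
\begin{equation}\label{eq:primal}
\sum_{Q\in\cL,\ \deg Q\le m}\gamma_N(Q+R)=\sum_{x\in\Z^m}e(s\cdot x)\,g_m(x).
\end{equation}
Take $s=0$ and sum over $x_m,x_{m-1},\dots$ in turn. Each sum is a value of the periodized Gaussian density $\vartheta_k$, which is positive. The products converge because $v_k$ grows exponentially.
\end{proof}

\section{The Number of Polynomials in Terms of the Theta Series}

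Our main result is the following.

\begin{thm}\label{thm:main}
As $N\to\infty$,
\[
\#\cZ_N(K)\sim\Theta_N\,Z_N(K).
\]
More generally, fix integers $r\ge1$ and $b$, and a real polynomial $R$ with $R(0)=0$. Then
\[
\sum_{\substack{f\in\cZ_N(K)\\ f(0)\equiv b\ (\mathrm{mod}\ r)}}e(\Tr_fR)=\big(\Theta_N(R)+o(1)\big)\frac{Z_N(K)}{r}.
\]
\end{thm}

The proof rests on two propositions. The first replaces the lattice sum by an ensemble average. Put
\[
m_0=\lceil\log^2N\rceil,\qquad \sigma=\exp(-\log^3N),\qquad \rho(x)=\prod_{k=1}^{m_0}\frac1\sigma\Big(1-\frac{|x_k|}\sigma\Big)_+ .
\]
Let $K^\pm$ be the dilates of $K$ about $z_0$ by the factors $1\pm N^{-5}$, so that $Z_N(K^\pm)\sim Z_N(K)$. For monic $f,g$ of degree $N$, let $\dist(f,g)$ be the least $\eta$ such that their roots can be matched within distance $\eta$.

\begin{prop}\label{prop:sandwich}
For $h:\Z^{m_0}\to[0,2]$ put $W_h(f)=\sum_xh(x)\rho(X^{(m_0)}(f)-x)$. Let $S_h$ be the sum of $h(X^{(m_0)}(f))$ over the $f\in\cZ_N(K)$ with $f(0)\equiv b\pmod r$. Then, uniformly in $h$,
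\[
(1-o(1))\int_{\cP_N(K^-)}W_h-o(Z_N(K))\le rS_h\le(1+o(1))\int_{\cP_N(K^+)}W_h+o(Z_N(K)).
\]
Moreover, uniformly in closed sets $\cB\subseteq\cP_N(K)$,
\begin{equation}\label{eq:transfer}
\#(\cB\cap\cZ_N(K))\le2\sigma^{-m_0}\vol\{f\in\cP_N(K^+):\dist(f,\cB)\le N^{-5}\}+o(Z_N(K)).
\end{equation}
\end{prop}

The second proposition concerns the point process alone. The law of the variables $Y_k=\Tr_fF_k$ does not depend on $z_0$ or $c$.

\begin{prop}\label{prop:fourier}
\begin{enumerate}
\item As $N\to\infty$, any fixed number of the $Y_k$, $k\ge1$, converge jointly in law to independent Gaussian variables with means $\mathfrak m(F_k)$ and variances $2k/\beta$.
\item There is an absolute constant $C$ such that, for large $N$ and every real polynomial $Q$ of degree $1\le k\le m_0$,
\[
|\E\,e(\Tr_fQ)|\le\exp\big(-\|Q\|^2/(Ck^{10})\big)+2e^{-\sqrt N/4}.
\]
\end{enumerate}
\end{prop}

Both propositions are proved in Section~\ref{sec:proofs}. We now deduce the theorem.

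\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $R=\sum s_kM_k$, and apply Proposition~\ref{prop:sandwich} to $h(x)=1$ and to $h(x)=1+\mathrm{Re}(\zeta e(s\cdot x))$ with $\zeta=1,i$. It then suffices to show, for each fixed $R$, that the average of $\sum_xe(s\cdot x)\rho(X^{(m_0)}-x)$ over $\cP_N(K^\pm)$ is $\Theta_N(R)+o(1)$. By Poisson summation this average equals
\[
\sum_{t\in\Z^{m_0}}\widehat\rho(t+s)\;\E^\pm e\Big(\Tr_f\Big(R+\sum_kt_kM_k\Big)\Big),
\]
where $\E^\pm$ refers to $K^\pm$. We have $0\le\widehat\rho\le1$ and $\sum_t\widehat\rho(t+s)\le\sigma^{-m_0}=e^{O(\log^5N)}$. The bounds \eqref{eq:count} hold uniformly for $K^\pm$. Part 2 of Proposition~\ref{prop:fourier} therefore shows that the terms of norm greater than $A$ contribute an amount that tends to $0$ as $N\to\infty$ and then $A\to\infty$. The other terms come from a fixed finite set of $Q\in\cL$. For each of them $\widehat\rho(t+s)\to1$, and the expectation is $\gamma_N(Q+R)+o(1)$ by part 1. The first statement of the theorem follows from the second and Lemma~\ref{lem:theta}.
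\end{proof}

\section{Examples}

\subsection{Algebraic Integers with All Conjugates in $K$}

\begin{cor}\label{cor:alg}
The proportion of reducible polynomials in $\cZ_N(K)$ is exponentially small in $N$. The number of algebraic integers of degree $N$ with all conjugates in $K$ is asymptotic to $N\Theta_NZ_N(K)$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, $\#\cZ_j(K)\le CZ_j(K)$ for all $j$. By \eqref{eq:Z}, the proportion of reducible polynomials is at most
\[
C\sum_{1\le j\le N/2}\frac{Z_j(K)Z_{N-j}(K)}{Z_N(K)}\le\sum_{1\le j\le N/2}(C\sqrt N)^jc^{-j(N-j)} .\qedhere
\]
\end{proof}

For the disc $|z|\le c$ this counts the algebraic integers of house at most $c$. In this case $Q_0=0$ for all $Q\in\cL$, so that
\[
\Theta_N=\sum_{Q=\sum q_kz^k\in\cL}\exp\Big(-2\pi^2\sum_kk\,c^{2k}q_k^2\Big)>1
\]
does not depend on $N$. The volume therefore underestimates the count by a constant factor, for every $c>1$. For other sets $K$, $\Theta_N$ is an almost periodic function of $N$.

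\subsection{Isogeny Classes of Abelian Varieties}

Let $q$ be a power of a prime $p$, and let $K=[-2\sqrt q,2\sqrt q]$. To $f\in\cZ_g(K)$ we attach the Weil polynomial $x^gf(x+q/x)$. By the Honda--Tate theorem \cite{Ta} (see also \cite{DH}), this puts the $f$ with $p\nmid f(0)$ in bijection with the isogeny classes of ordinary abelian varieties of dimension $g$ over $\F_q$. If $q=p$, it puts all of $\cZ_g(K)$ in bijection with all isogeny classes of dimension $g$.

Here $(M_k)_0$ is the constant term of $M_k(x+q/x)$. This is an integer, since it counts the aperiodic necklaces of length $k$ and weight $0$ on one letter of weight $1$ and $q$ letters of weight $-1$. Hence $\Theta_g$ is a constant $\Theta(q)$. Since $2\pi^2v_k=4\pi^2q^k/k$, Lemma~\ref{lem:theta} gives $|\Theta(q)-1|<3\cdot10^{-34}$.

\begin{cor}
Let $q$ be fixed and $g\to\infty$. If $q$ is prime, the number of isogeny classes of abelian varieties of dimension $g$ over $\F_q$ is asymptotic to
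\[
\Theta(q)\,q^{g(g+1)/4}\,\frac{2^g}{g!}\prod_{j=1}^g\Big(\frac{2j}{2j-1}\Big)^{g+1-j}.
\]
For every $q$, the number of ordinary classes is asymptotic to $1-1/p$ times this expression. In both families almost all classes are simple, and the proportion with trace of Frobenius $a$ tends to
\[
(1+\epsilon_{q,a})\frac{e^{-a^2/4q}}{\sqrt{4\pi q}},\qquad\text{where }|\epsilon_{q,a}|<10^{-33}.
\]
\end{cor}

\begin{proof}
The counts are Theorem~\ref{thm:main} with $r=1$ and $r=p$. For $g\ge3$, an irreducible $f$ gives an irreducible Weil polynomial, so simplicity follows from Corollary~\ref{cor:alg}. The trace of Frobenius is $X_1$. Apply the theorem with $R=sz$, and invert the Fourier series in $s$. By \eqref{eq:primal}, the limiting proportion is $\Theta(q)^{-1}\lim_m\sum_{x_1=a}g_m(x)$. The first coordinate is centered with variance $2q$, and the sums over the others are bounded as in Lemma~\ref{lem:theta}.
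\end{proof}

\subsection{The Spacings of Conjugates}

Let $K$ be an interval, and write the roots of $f$ as $\psi(\theta_j)$ with $0\le\theta_1\le\dots\le\theta_N\le\pi$. For a continuous function $\varphi$ of compact support on $\R^\ell$, put
\[
H(f)=\frac1N\sum_{j=1}^{N-\ell}\varphi\big(N(\theta_{j+1}-\theta_j),\dots,N(\theta_{j+\ell}-\theta_j)\big).
\]

\begin{thm}\label{thm:gaps}
If $f$ is chosen uniformly from $\cZ_N(K)$, then $H(f)-\E H\to0$ in probability.
\end{thm}

\begin{rem}
The average $\E H$ is taken over a $\beta=1$ Jacobi ensemble. Its correlation functions are the Pfaffians of \cite[Appendix A]{BS}, and its bulk limit is that of the Gaussian orthogonal ensemble \cite{Fo}. So the conjugates of a typical algebraic integer in $K$, and the Frobenius angles of a typical isogeny class over $\F_p$, are spaced like the eigenvalues of a real symmetric random matrix.
\end{rem}

\section{Proofs}\label{sec:proofs}

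From now on $N$ is large, constants $C$ may depend on $K$ and $r$, and $m=\lceil N^{0.6}\rceil$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. We use three standard facts about $K$.
\begin{itemize}
\item The potential $\int\log|z-w|\,d\mu(w)$ lies between $\log c$ and $\log c+C\dist(z,K)^{1/2}$.
\item A disc of radius $t$ has $\mu$-measure at most $C\sqrt t$.
\item For $k\ge1$, $|F_k^{(j)}|\le C_jk^{2j}$ within distance $k^{-2}$ of $K$.
\end{itemize}

\subsection{Regular Polynomials}

Call $f\in\cP_N(K)$ \emph{regular} if
\[
\Delta_*(f):=\prod_{i<j}\max(|\alpha_i-\alpha_j|,N^{-6})\ge c^{N^2/2}\exp(-N^{1.1}).
\]
Call a monic real polynomial \emph{good} if it is within distance $N^{-4}/2$ of a regular one.

\begin{lemma}\label{lem:irregular}
The irregular elements of $\cP_N(K)$ have volume at most $e^{-N}Z_N(K)$, and at most $e^{-N}Z_N(K)$ of them lie in $\cZ_N(K)$.
\end{lemma}

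\begin{proof}
By \eqref{eq:Z}, $Z_N(K)=c^{N^2/2}e^{O(N\log N)}$. The first claim follows by integrating $2^M|\Delta|\le2^N\Delta_*$ over the roots.

For the second, cut $K$ into $O(N^{16})$ cells of diameter at most $N^{-8}$. Sort the irregular integer polynomials into at most $N^{CN}$ classes according to the number of roots in each cell. Fix a class, and a member of it with roots $\zeta_1,\dots,\zeta_N$. The roots of any other member $f$ can be labelled so that $|\alpha_j-\zeta_j|\le N^{-8}$. Order the $\zeta_k$ in the manner of Leja, so that $\zeta_k$ maximizes
\[
L_k=\prod_{j<k}\max(|\zeta_k-\zeta_j|,N^{-6})
\]
among the roots not yet chosen. Then $\prod_kL_k<c^{N^2/2}\exp(-N^{1.1})$.

Consider the divided difference
\[
\frac1{2\pi i}\oint\frac{f(z)\,dz}{\prod_{j\ge k}(z-\zeta_j)},
\]
taken over the boundary of the union of the discs of radius $N^{-7}$ about $\zeta_k,\dots,\zeta_N$. It equals $a_k$ plus a function of $a_1,\dots,a_{k-1}$. On the contour, $|z-\alpha_j|\le(1+1/N)|z-\zeta_j|$ for $j\ge k$. Also, $z$ is within $N^{-7}$ of some $\zeta_i$ with $i\ge k$, so $\prod_{j<k}|z-\alpha_j|\le(1+2/N)^kL_k$. The divided difference therefore has modulus at most $L_k$. Given the earlier coefficients, $a_k$ can thus take at most $1+2L_k$ values. It can also take at most $1+4Nc^k$ values, since $|Y_k|\le2N$.

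Put $\epsilon_k=\log^+(c^k/L_k)$. Then $\epsilon_k\le Ck\log N$ and $\sum\epsilon_k\ge N^{1.1}$. The number of values of $a_k$ is at most
\[
5Nc^k\exp\big(-\min(\epsilon_k,k\log c)\big)\le5Nc^k\exp\big(-\epsilon_k/(C\log N)\big).
\]
Multiplying over $k$ and summing over the classes gives the bound $c^{N^2/2}\exp\big(CN\log N-N^{1.1}/(C\log N)\big)$.
\end{proof}

\begin{lemma}\label{lem:good}
Let $f$ be good.
\begin{enumerate}
\item For every real Lipschitz function $\phi$ of compact support,
\[
\Big|\Tr_f\phi-N\int\phi\,d\mu\Big|\le N^{0.55}\|\nabla\phi\|_2+N^{-3}\|\nabla\phi\|_\infty .
\]
\item If $\dist(z,K)\le1$ and $z$ is at least $\sigma^2$ away from the roots of $f$, then $|f(z)|\ge c^N\exp(-N^{0.56})$.
\item If $g$ is a polynomial of degree at most $k$, where $1\le k\le m$, then $\sup_K|g|\le c^{k/8}\max_j|g(\alpha_j)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $\nu$ be the sum of the uniform probability measures on the circles of radius $N^{-6}$ about the roots of the nearby regular polynomial $f_0$. By subharmonicity, $\iint\log|z-w|\,d\nu\,d\nu\ge2\log\Delta_*(f_0)-6N\log N$. The logarithmic energy of $\nu-N\mu$ therefore satisfies
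\[
I\le N^2\log c-2\log\Delta_*(f_0)+7N\log N\le3N^{1.1}.
\]
By Cauchy--Schwarz, $|\int\phi\,d(\nu-N\mu)|\le(I/2\pi)^{1/2}\|\nabla\phi\|_2$. Finally $|\Tr_f\phi-\int\phi\,d\nu|\le N^{-3}\|\nabla\phi\|_\infty$. This argument does not use $c>1$.

Now fix a Lipschitz cutoff $0\le\chi\le1$ equal to $1$ within distance $1$ of $K$. For a set $S$ of at most $k$ points put $\tau_S(w)=\min\big(1,(2-N^2\dist(w,S))_+\big)$. Then
\[
\|\nabla\tau_S\|_2\le C\sqrt k,\qquad\|\nabla\tau_S\|_\infty\le N^2,\qquad\int\tau_S\,d\mu\le Ck/N .
\]

2. Put $\phi(w)=\chi(w)\log\max(|z-w|,N^{-2})$. Then $\int\phi\,d\mu\ge\log c$, $\|\nabla\phi\|_2\le C\sqrt{\log N}$ and $\|\nabla\phi\|_\infty\le CN^2$. Also
\[
\log|f(z)|\ge\Tr_f\phi-2\log^3N\cdot\Tr_f\tau_{\{z\}}.
\]
Apply part 1 to both terms.

3. Put $\varepsilon=(\log c)/16$. Suppose that $\sup_K|g|=1$ and $|g(\alpha_j)|<e^{-2\varepsilon k}$ for all $j$. The Remez inequality \cite[Theorem 5.1.2]{BE} says that a real trigonometric polynomial of degree $n$ which is bounded by $1$ off a set of measure $t\le\pi/2$ is bounded by $e^{4nt}$. Applied to $|g\circ\psi|^2$, it shows that $\mu\{|g|>e^{-\varepsilon k}\}\ge\kappa$ for some $\kappa=\kappa(\varepsilon)>0$.

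Write $g(w)=a\prod(w-\zeta_i)$, let $S=\{\zeta_i\}$, and put
\[
u(w)=\frac1k\Big(\log|a|+\sum_i\log\max(|w-\zeta_i|,N^{-2})\Big),\qquad
\phi=\chi\min\big(1,(2+u/\varepsilon)_+\big)-\tau_S .
\]
We have $u\ge k^{-1}\log|g|$, with equality wherever $\tau_S<1$. Hence $\phi\le0$ at every $\alpha_j$, whereas $\int\phi\,d\mu\ge\kappa-Ck/N$. Since $\|\nabla\phi\|_2\le C(\sqrt{\log N}+\sqrt k)\le CN^{0.3}$ and $\|\nabla\phi\|_\infty\le CN^2$, part 1 gives $\kappa N\le CN^{0.85}$. This is a contradiction.
\end{proof}

\subsection{Three Ways of Moving the Roots}

By the \emph{slice} over $x\in\R^k$ we mean the set of monic real polynomials of degree $N$ with $X^{(k)}=x$. It carries Lebesgue measure in $a_{k+1},\dots,a_N$.

\medskip\noindent{\it Rounding.}
The \emph{tile} of $f$ is the set of polynomials $f+u$, where
\[
u=\sum_{k=m+1}^Nu_kc^{N-k}F_{N-k},\qquad u_k\in[-\tfrac12,\tfrac12)\ \ (k<N),\quad u_N\in[-\tfrac r2,\tfrac r2).
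\]
For $x\in\Z^m$, the slice over $x$ is partitioned by the tiles of its integer points with $f(0)\equiv b\pmod r$. Each tile has measure $r$.

\begin{lemma}\label{lem:round}
If $f$ is good and $u$ is as above, then $\dist(f\pm u,f)\le2N\sigma^2$. If the roots of $f$ are real and more than $2\sigma^2$ apart, then the roots of $f\pm u$ are real.
\end{lemma}

\begin{proof}
On the boundary of the union of the discs of radius $\sigma^2$ about the roots of $f$, we have $|u|\le Cc^{N-m}<|f|$ by Lemma~\ref{lem:good}. Apply Rouch\'e's theorem to each component. In the second case each disc contains exactly one root, which is real by symmetry.
\end{proof}

\noindent{\it Restoring real roots.}
For the disc let $T$ be the identity. For the interval let
\[
Tf(z)=\cos\Big(\sigma\frac d{dz}\Big)f(z)=\frac{f(z+i\sigma)+f(z-i\sigma)}2 .
\]
This linear map is unipotent and triangular in the coefficients. So it maps the slice over $x\in\R^k$ onto the slice over a point $Tx\in\R^k$, preserving measure. The $j$th coordinate of $T^{\pm1}x$ is $x_j$ plus a function of the earlier coordinates.

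\begin{lemma}\label{lem:T}
We have $\dist(T^{\pm1}f,f)\le8N^2\sigma$ for every monic $f$ of degree $N$. Suppose that $K$ is an interval and $f$ is real. If all roots of $f$ satisfy $|\mathrm{Im}\,\alpha|\le\sigma$, then $Tf$ has only real roots. If all roots of $f$ are real, then those of $Tf$ are at least $\pi\sigma/N$ apart.
\end{lemma}

\begin{proof}
At distance at least $4N\sigma$ from the roots, $|\sigma^jf^{(j)}/f|\le4^{-j}$. The Taylor coefficients of $\cos$ and $\sec$ have modulus at most $1$, so Rouch\'e's theorem gives the first claim.

For the second, let $z=x+iy$ with $y>0$. For a factor $g(z)=(z-a)^2+t^2$ with $|t|\le\sigma$,
\[
|g(z+i\sigma)|^2-|g(z-i\sigma)|^2=8\sigma y\big((x-a)^2+y^2+\sigma^2-t^2\big)>0 .
\]
Real linear factors satisfy the same inequality. Thus $|f(z+i\sigma)|>|f(z-i\sigma)|$, and $Tf(z)\ne0$.

For the last claim, note that $Tf(x)=\mathrm{Re}\,f(x+i\sigma)$ on $\R$. The argument of $f(x+i\sigma)$ decreases from $N\pi$ to $0$ at a rate of at most $N/\sigma$.
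\end{proof}

On bounded sets $|M_k'|\le C^k$. The lemma therefore has the following consequence for $x\in\R^{m_0}$.
\begin{equation}\label{eq:Tsmall}
\begin{gathered}
\text{If the slice over $x$ contains a good polynomial,}\\
\text{then }|T^{\pm1}x-x|_\infty\le\sqrt\sigma .
\end{gathered}
\end{equation}

\noindent{\it Flowing.}
Let $\cR$ be a compact set of regular polynomials. Let $\cR(\eta)$ be the set of monic real polynomials within distance $\eta$ of $\cR$; for the interval we also require that all their roots be real. Let $V_k(x;\eta)$ be the measure of the part of the slice over $x\in\R^k$ that lies in $\cR(\eta)$. For $s\in\R^k$, define a linear functional $\lambda_s$ on polynomials of degree less than $k$ by $\lambda_s(M_l')=s_l$.

\begin{lemma}\label{lem:flow}
There is a constant $C_0$ with the following property. If $k\le m$, $\omega\ge N^{C_0}c^{k/2}\max_{l<k}|\lambda_s(F_l)|$ and $\eta+\omega\le N^{-5}$, then for every $x\in\R^k$,
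\[
V_k(x;\eta)\le e^\omega V_k(x+s;\eta+\omega).
\]
\end{lemma}

\begin{proof}
For good $f$ consider the real symmetric matrix
\[
\mathbf G=\Big[\sum_jF_l(\alpha_j)F_{l'}(\overline{\alpha_j})\Big]_{l,l'=0}^{k-1}.
\]
If $g=\sum y_lF_l$ with $y\in\R^k$, then part 3 of Lemma~\ref{lem:good} gives
\[
|y|\le\|g\|_{L^2(\mu)}\le c^{k/8}(y^{\mathsf T}\mathbf Gy)^{1/2}.
\]
Hence $\|\mathbf G^{-1}\|\le c^{k/4}$. Put
\[
y=\mathbf G^{-1}\big(\lambda_s(F_l)\big)_{l<k},\qquad\xi_f(z)=\sum_{l<k}y_lF_l(\bar z),
\]
and let each root $\alpha_j$ move with velocity $\xi_f(\alpha_j)$. By construction $\sum_j\xi_f(\alpha_j)g(\alpha_j)=\lambda_s(g)$ whenever $\deg g<k$. So $X^{(k)}$ moves with constant velocity $s$.

The derivative of $y$ with respect to a root is $-\mathbf G^{-1}(\partial\mathbf G)y$. On the convex set $\{\dist(z,K)\le N^{-4}\}$, the function $\xi_f$, its Lipschitz constant in $z$, and its derivatives with respect to the roots are therefore all at most $N^Cc^{k/2}\max|\lambda_s(F_l)|$. With a suitable $C_0$, the roots of an element of $\cR(\eta)$ move by at most $\omega$ in unit time. In particular the polynomial remains good.

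The field commutes with conjugation and is Lipschitz. So real roots remain real and distinct roots remain distinct. The derivative of $\log|\Delta|$ along the flow is
\[
\sum_{i<j}\mathrm{Re}\,\frac{\xi_f(\alpha_i)-\xi_f(\alpha_j)}{\alpha_i-\alpha_j}.
\]
After enlarging $C_0$, this quantity and the divergence of the field in root coordinates are each at most $\omega/2$ in modulus. On polynomials with distinct roots, the time-one map is thus a diffeomorphism onto its image, with Jacobian at least $e^{-\omega}$ in coefficient space. As it translates $X^{(k)}$, its restriction to a slice has the same Jacobian. Polynomials with a multiple root form a null set in every slice, because the discriminant is a nonconstant polynomial in $a_N$.
\end{proof}

We use the lemma in two cases.
\begin{enumerate}
\item[(A)] $m_0<k\le m$ and $s=(0,\dots,0,s_k)$ with $|s_k|\le1$. Since $M_k'$ is monic, we may take $\omega=\omega_k:=N^{C_0}c^{1-k/2}$. The sum of these numbers is negligible.
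\item[(B)] $k=m_0$ and $|s|_\infty\le2\sqrt\sigma$. Since $z^{j-1}=j^{-1}\sum_{d\mid j}dM_d'$, we have $|\lambda_s(F_l)|\le C^{m_0}\sqrt\sigma$. So we may take a negligible $\omega=\omega_0$.
\end{enumerate}

\subsection{The Proof of Proposition~\ref{prop:sandwich}}

For $x\in\Z^k$ with $k\ge m_0$, let $h(x)$ denote the value of $h$ on the first $m_0$ coordinates. Put
\[
\Sigma_k^\pm(\eta)=\sum_{x\in\Z^k}h(x)V_k(T^{\pm1}x;\eta).
\]
Let $m_0<k\le m$ and fix $x\in\Z^{k-1}$. The points $T^{\pm1}(x,a)$, $a\in\Z$, all begin with $T^{\pm1}x$, and their last coordinates form a coset of $\Z$. Also $\int V_k(x',t;\eta)\,dt=V_{k-1}(x';\eta)$ for every $x'$. Averaging case (A) over $s_k\in[0,1)$, in both directions, gives
\[
\Sigma_k^+(\eta)\le e^{\omega_k}\Sigma_{k-1}^+(\eta+\omega_k),\qquad
\Sigma_{k-1}^-(\eta)\le e^{\omega_k}\Sigma_k^-(\eta+\omega_k).
\]
Next, case (B) and \eqref{eq:Tsmall} give, for $|s|_\infty\le\sigma$ and $x\in\Z^{m_0}$,
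\[
V_{m_0}(Tx;\eta)\le e^{\omega_0}V_{m_0}(x+s;\eta+\omega_0),\qquad
V_{m_0}(x+s;0)\le e^{\omega_0}V_{m_0}(T^{-1}x;\omega_0).
\]
Here we may assume that the left side is nonzero. Then \eqref{eq:Tsmall} applies at $Tx$ in the first inequality. In the second it applies at $x$, by one more use of case (B). Multiply by $h(x)\rho(s)$, integrate over $s$ and sum over $x$. Altogether there is a negligible $\omega$ such that, for negligible $\eta$,
\begin{equation}\label{eq:chain}
\Sigma_m^+(\eta)\le e^\omega\int_{\cR(\eta+\omega)}W_h,\qquad
\int_{\cR}W_h\le e^\omega\,\Sigma_m^-(\omega).
\end{equation}
Note also that $W_h\le\sigma^{-m_0}\sup h$.

\medskip\noindent{\it The upper bound.}
Let $\cR$ consist of all regular polynomials, and put $\eta=9N^2\sigma$. By Lemmas~\ref{lem:round} and~\ref{lem:T}, $T$ maps the tile of each integer point of $\cR$ into $\cR(\eta)$. The tiles of the points counted by $S_h$ are disjoint. So the regular polynomials contribute at most $\Sigma_m^+(\eta)$ to $rS_h$. The irregular ones contribute $o(Z_N(K))$ by Lemma~\ref{lem:irregular}. Since $\cR(\eta+\omega)\subseteq\cP_N(K^+)$, the bound follows from \eqref{eq:chain}.

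The same argument with $h=1$, $r=1$, and $\cR$ the regular part of $\cB$ proves \eqref{eq:transfer}.

\medskip\noindent{\it The lower bound.}
Let $\cR$ consist of the regular polynomials with all roots in $K^-$. By Lemma~\ref{lem:irregular},
\[
\int_{\cP_N(K^-)}W_h\le\int_\cR W_h+2\sigma^{-m_0}e^{-N}Z_N(K).
\]
Let $x\in\Z^m$, and let $g\in\cR(\omega)$ lie in the slice over $T^{-1}x$. Then $Tg$ is good and lies in the slice over $x$. So it lies in the tile of an integer polynomial $f$ with $f(0)\equiv b\pmod r$.

By Lemmas~\ref{lem:round} and~\ref{lem:T}, the roots of $f$ are at a negligible distance from $K^-$. For the interval they are also real, because those of $Tg$ are real and at least $\pi\sigma/N$ apart. In either case $f\in\cZ_N(K)$. Hence $\Sigma_m^-(\omega)\le rS_h$, and \eqref{eq:chain} completes the proof.\qed

\subsection{The Proof of Proposition~\ref{prop:fourier}}

Consider $n$ points $x_j=2\cos\theta_j$ in $[-2,2]$ with density proportional to
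\begin{equation}\label{eq:gas}
|\Delta(x)|^\beta\prod_j(2+x_j)^\delta,\qquad\delta\in\{0,1\},
\end{equation}
and put $y_l=\sum_j2\cos l\theta_j$. For the interval we take $n=N$ and $\delta=0$, and then $Y_l=y_l$. For the disc we take $n=\lceil N/2\rceil$, with $\delta=1$ exactly when $N$ is even. Appendix~\ref{app} shows that in this case
\begin{equation}\label{eq:disc}
Y_l=y_l+\delta(-1)^l-l\,[z^l]\log G(z),\qquad G(z)=1+\sum_{l\ge1}h_lz^l,
\end{equation}
where $[z^l]$ denotes the coefficient of $z^l$ and
\[
h_l=\sum_{j=1}^nw_j\cos l\theta_j+\delta(-1)^lw_0 .
\]
The $n+\delta$ weights $w_j$ are uniformly distributed on the simplex and independent of the points. Moreover $\mathrm{Re}\,G>1/2$ on the unit disc.

By Selberg's formula, the normalizing constant in \eqref{eq:gas} is $e^{O(n\log n)}$. Hence, with probability at least $1-e^{-N}$, the polynomial $\prod(z-x_j)$ is regular for the set $[-2,2]$, with $n$ in place of $N$. Part 1 of Lemma~\ref{lem:good} then gives
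\begin{equation}\label{eq:apriori}
\Pr\Big\{\max_{1\le l\le2m_0}|y_l|>N^{0.6}\Big\}\le e^{-N}.
\end{equation}

\medskip\noindent{\it Part 1.}
This is a standard central limit theorem (compare \cite{J2}). We derive it in order to fix the constants. In the angles, the density is proportional to
\[
\prod_{i<j}\Big|\sin\frac{\theta_i-\theta_j}2\,\sin\frac{\theta_i+\theta_j}2\Big|^\beta\prod_j\sin\frac{\theta_j}2\,\cos^{1+2\delta}\frac{\theta_j}2 .
\]
The field $\partial=\sum_j2\sin k\theta_j\,\partial/\partial\theta_j$ is tangent to the boundary of the ordered simplex. So $\E[\Psi D+\partial\Psi]=0$ for smooth $\Psi$, where $D$ is the divergence of $\partial$ with respect to the density. From the identity
\[
(\sin k\theta-\sin k\theta')\cot\frac{\theta-\theta'}2=\cos k\theta+\cos k\theta'+2\sum_{l=1}^{k-1}\cos\big(l\theta+(k-l)\theta'\big)
\]
we find, for fixed $k,l\ge1$,
\begin{align*}
D&=\beta n(y_k-\mathfrak m_k)+O\Big(\sum_{1\le j<k}|y_jy_{k-j}|+\sum_{1\le j\le k}|y_j|\Big),\\
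\partial y_l&=-2nl\,\mathbf 1_{k=l}+O\Big(\sum_{1\le j\le k+l}|y_j|\Big),\\
\mathfrak m_k&=\mathbf 1_{k\text{ even}}-\frac{1+(-1)^k(1+2\delta)}\beta .
\end{align*}
Take $\Psi=y_k$, and use \eqref{eq:apriori} on one factor of each product $y_jy_{k-j}$. Induction on $k$ gives $\E y_k^2=O(1)$. Now take $\Psi=\exp(i\sum t_ly_l)$. Every subsequential limit law satisfies
\[
\beta\,\E[(y_k-\mathfrak m_k)\Psi]=2ikt_k\,\E\Psi .
\]
So the $y_k$ converge to independent Gaussians with means $\mathfrak m_k$ and variances $2k/\beta$.

For the interval, $\mathfrak m_k=-\mathbf 1_{k\text{ even}}$, as required. For the disc, $\mathfrak m_k=-\delta(-1)^k$. Given the points, $h_l$ has mean $O((1+|y_l|)/n)$ and variance $O(1/n)$, so $h_l\to0$ in probability. The claim follows from \eqref{eq:disc}.

\medskip\noindent{\it Part 2.}
Put $A=\|Q\|$ and define the polynomial $g$ by $g(2\cos\theta)=2\pi\sum_{l=1}^k2Q_l\cos l\theta$. For the interval, $2\pi\Tr_fQ$ equals $\sum_jg(x_j)$ up to a real constant. For the disc we condition on the weights. There is then one further term, coming from $\log G$, which is also a polynomial in the $x_j$.

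Let $C_1\ge1$ be a large constant, and put
\[
B=\min\Big(\frac{A^2}{C_1k^{10}},\sqrt N\Big),\qquad d=\frac B{NA}\le N^{-3/4},\qquad
\xi(x)=\frac dA(4-x^2)g'(x).
\]
On $[-2,2]$ we have $|\xi|\le Ck^3d$ and $|\xi'|\le Ck^5d$. Deform the simplex $-2<x_1<\dots<x_n<2$ by $x_j\mapsto x_j+i\xi(x_j)$. On this simplex the density \eqref{eq:gas} is a polynomial, so the integrand of $\E e(\Tr_fQ)$ is entire. Each face stays inside one of the complex hyperplanes $x_j=x_{j+1}$ or $x_j=\pm2$, on which a holomorphic $n$-form vanishes. By Stokes' theorem the integral is unchanged.

The density and the volume element are multiplied by $O(N^2)$ factors of the form $1+it$, with $t$ real and $|t|\le\sup|\xi'|$. Their product has modulus at most
\[
\exp(CN^2k^{10}d^2)\le\exp(CB/C_1).
\]
By Taylor's formula,
\[
\mathrm{Im}\sum_jg(x_j+i\xi(x_j))=\frac dA\sum_j(4-x_j^2)g'(x_j)^2+O(Nk^{16}Ad^3).
\]
The error term is $o(B)$, and the main term is nonnegative. Outside the event in \eqref{eq:apriori},
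\[
\sum_j(4-x_j^2)g'(x_j)^2=16\pi^2\sum_j\Big(\sum_llQ_l\sin l\theta_j\Big)^2
=8\pi^2n\sum_ll^2Q_l^2+O(k^3A^2N^{0.6})\ge nA^2,
\]
so that the main term is at least $B/2$.

For the disc, each $h_l$ with $l\le k$ changes by $O(k^5d)$. The Taylor coefficients of $1/G$ are bounded by $2$. So, modulo $z^{k+1}$, $G$ is multiplied by $1$ plus a series whose coefficients have absolute sum $O(k^7d)$. The extra term in the phase therefore changes by $O(k^9Ad)=o(B)$.

If $C_1$ is large enough, we conclude that
\[
|\E\,e(\Tr_fQ)|\le e^{B/4}\big(e^{-B/2}+e^{-N}\big),
\]
which implies the stated bound.\qed

\subsection{The Proof of Theorem~\ref{thm:gaps}}

We show that $H$ is exponentially concentrated for the point process, and then apply \eqref{eq:transfer}. The concentration argument is the usual one based on the Pr\'ekopa--Leindler inequality; compare \cite{BL}.

Let $p(\theta)$ be the density of the ordered angles, and let $g_j=\theta_{j+1}-\theta_j$. The function $\log(\sin(g/2)/g)$ is concave on $(0,2\pi)$, so $\log p-\sum_j\log g_j$ is concave. Hence
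\[
p\Big(\frac{\theta+\theta'}2\Big)\ge\sqrt{p(\theta)p(\theta')}\,\prod_j\frac{g_j+g_j'}{2\sqrt{g_jg_j'}} .
\]
Fix $\varepsilon>0$, and suppose that the values of $H$ at $\theta$ and $\theta'$ differ by at least $\varepsilon$. Since $\varphi$ is continuous with compact support, there is a $\kappa=\kappa(\varepsilon,\varphi)>0$ such that $|\log(g_j/g_j')|\ge\kappa$ for at least $\kappa N$ indices $j$. The product above is then at least $e^{\kappa'N}$, where $\kappa'>0$ depends only on $\kappa$.

By the Pr\'ekopa--Leindler inequality, two events on which the values of $H$ are $\varepsilon$ apart have probabilities whose product is at most $e^{-2\kappa'N}$. Thus $H$ is within $\varepsilon$ of its median with probability at least $1-4e^{-2\kappa'N}$. Since $H$ is bounded, it follows that $\Pr\{|H-\E H|\ge3\varepsilon\}\le4e^{-2\kappa'N}$ for large $N$.

Now apply \eqref{eq:transfer} with $\cB=\{|H-\E H|\ge4\varepsilon\}$. Suppose that $f\in\cP_N(K^+)$ is within distance $N^{-5}$ of an element of $\cB$. The angles of $f$, measured relative to $K^+$, differ from the angles of that element by $O(N^{-5/2})$. This changes $H$ by $o(1)$. The volume in \eqref{eq:transfer} is therefore at most $4e^{-2\kappa'N}Z_N(K^+)$. Since $\sigma^{-m_0}=e^{O(\log^5N)}$, we get $\#(\cB\cap\cZ_N(K))=o(Z_N(K))$. Theorem~\ref{thm:main} and Lemma~\ref{lem:theta} complete the proof.\qed

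\appendix
\section{The Disc as a $\beta=2$ Ensemble}\label{app}

We prove \eqref{eq:disc}. The change of variables is classical in the theory of orthogonal polynomials on the unit circle; compare \cite{KN}. We may assume that $K$ is the unit disc. Put $f^*(z)=z^Nf(1/z)$ and $P_\pm=f^*\pm zf$.

Suppose that all roots of $f$ lie in the open disc. Then $zf/f^*$ is a Blaschke product of degree $N+1$ which vanishes at $0$. So $P_+=\prod_\zeta(1-\zeta z)$ for $N+1$ distinct points $\zeta$ of the unit circle, and
\[
\frac{P_-}{P_+}=\sum_\zeta\nu_\zeta\frac{1+\zeta z}{1-\zeta z},\qquad\nu_\zeta=\nu_{\bar\zeta}>0,\qquad\sum_\zeta\nu_\zeta=1 .
\]
Consequently
\[
f^*=P_+G,\qquad\text{where }G(z)=\sum_\zeta\frac{\nu_\zeta}{1-\zeta z}\ \text{ has real part greater than }\tfrac12 .
\]
Since $P_+(1)=2f(1)\neq0$, the points $\zeta$ are $n$ pairs $e^{\pm i\theta_j}$, together with $-1$ when $N$ is even. Conversely, for any such points and weights, $P_+G$ has no zeros in the closed disc, and it is $f^*$ for a unique $f$. Put $w_j=2\nu_{e^{i\theta_j}}$, and $w_0=\nu_{-1}$ when $N$ is even. Taking logarithms in $f^*=P_+G$ gives \eqref{eq:disc}.

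It remains to find the law of the points and weights. Write $x=z+1/z$ and $p(x)=\prod_j(x-x_j)$. If $N=2n-1$, then
\[
P_+=z^np(x),\qquad P_-=(1-z^2)z^{n-1}q(x),\qquad\frac qp=\sum_j\frac{w_j}{x-x_j}.
\]
If $N=2n$, then
\[
P_+=(1+z)z^np(x),\qquad P_-=(1-z)z^nq(x),\qquad\frac qp=1+\sum_j\frac{(2+x_j)w_j}{x-x_j}.
\]
In both cases $f\mapsto(p,q)$ is an affine bijection onto the pairs of monic polynomials of the indicated degrees. Passing from $p$ to the $x_j$ has Jacobian $|\Delta(x)|$. For fixed $p$, the polynomial $q$ is an affine function of the weights. Its Jacobian is proportional to $|\Delta(x)|\prod_j(2+x_j)^\delta$, because the polynomials $p/(x-x_j)$ have determinant $\pm\Delta(x)$. So the points have the density \eqref{eq:gas} with $\beta=2$, and the weights are uniform on the simplex and independent of the points.

\end{document}
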